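\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}

\begin{document}
\title{Density of Hyperbolicity in Isentropes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston asked whether, for a dense set of values $h$, hyperbolic maps are dense among the real polynomials of degree $d$ with real critical points and entropy $h$. We show that the answer is no for every $d \geqslant 3$, since density fails whenever $0 < h < \log 2$. For cubics we also give infinitely many explicit values of $h$ at which density holds.
\end{abstract}

\maketitle

\section{Introduction}

Let $I = [-1, 1]$. For $d \geqslant 3$ and a sign $\epsilon$, let $P_d^\epsilon$ be the space of real polynomials $f$ of degree $d$ such that $f(I) \subseteq I$, $f(\partial I) \subseteq \partial I$, $f$ has $d-1$ distinct critical points in $(-1, 1)$, and $f'(-1)$ has sign $\epsilon$. Write $h(f)$ for the topological entropy of $f$ on $I$. The isentropes are the level sets:
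\[
L_d^\epsilon(h) = \{ f \in P_d^\epsilon \mid h(f) = h \}, \quad 0 \leqslant h \leqslant \log d.
\]
They are nonempty and connected (\cite{MTr}, \cite{BS1}), although they need not be locally connected \cite{BS2}.

A map in $P_d^\epsilon$ is hyperbolic if each of its critical points converges to an attracting cycle. Hyperbolic maps are dense in $P_d^\epsilon$ (\cite{KSS1}, \cite{KSS2}), and Thurston asked whether they can be found without changing the entropy (see \cite{vS} and \cite{Ko}). To be precise, let $H_d^\epsilon$ be the set of $h$ for which the hyperbolic maps of $L_d^\epsilon(h)$ are dense in $L_d^\epsilon(h)$.

\begin{question}[Thurston]
Is $H_d^\epsilon$ dense in $[0, \log d]$?
\end{question}

The entropy of a hyperbolic map is the logarithm of an algebraic integer, so only countably many levels are at stake. The closest earlier work is that of Kozlovski \cite{Ko}. He found a combinatorial obstruction which prevents certain maps, with all but one critical point attracted to cycles, from being approximated by hyperbolic maps of the same entropy. He conjectured a negative answer to the question, in the strong form that density fails at every level in $(0, \log d)$. The difficulty is to place an obstructed map on a prescribed algebraic level, and to our knowledge the question has remained open in every degree $d \geqslant 3$. In this paper we answer Thurston's question negatively, and we show that the strong form of the conjecture is nevertheless false.

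Our argument has a parallel in the treatment of core entropy by Kewarth \cite[sections 3 and 4]{Ke}. There a leading eigenvector of the graph of pairs of postcritical points is viewed as a pseudometric. Its zeros come from periodic pieces of the dynamics, and it is determined up to scale by a finite system of first return relations. Kewarth uses this to measure how the eigenvalue responds to the kneading data. We go the other way, and hold the eigenvalue fixed in order to constrain the kneading data. For interval maps the existence of such an \emph{eigenmetric} goes back to Milnor and Thurston \cite{MT}, and we recall it in section \ref{background}. Section \ref{zeros} describes its zeros.

Section \ref{folds} contains the main construction. We add a small fold at one end of a piecewise linear map of slope $\lambda$, in such a way that the old turning points fall into a cycle while the new one never meets a turning point again. We do not follow the new orbit in the interval. Instead we read its linear relations modulo $2$, and in an absolute value for which $\lambda$ is small. The use of conjugates of the slope to study periodicity is classical, see \cite{Sc} and \cite{Th}. In section \ref{firstreturns} we show that one first return determines the eigenmetric, on the relevant interval, for all nearby polynomials of the same entropy. This is an explicit instance of the obstruction of \cite{Ko}.

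Section \ref{mainproof} combines these steps to obtain our main result:

\begin{theorem}
\label{mainthm}
Fix $d \geqslant 3$ and a sign $\epsilon$. For every $0 < h < \log 2$ the isentrope $L_d^\epsilon(h)$ has a nonempty relatively open subset containing no hyperbolic map. In particular $H_d^\epsilon$ is not dense in $[0, \log d]$.
\end{theorem}

In higher degree the argument reaches beyond $\log 2$. Call an algebraic integer \emph{even} if all coefficients of its minimal polynomial, other than the leading one, are even.

\begin{theorem}
\label{eventhm}
Let $\lambda \geqslant 2$. Suppose that $\epsilon = -$ and $\lambda \leqslant d-1$, or that $\epsilon = +$ and $\lambda \leqslant d-2$. If $\log \lambda \in H_d^\epsilon$ then $\lambda$ is an even algebraic integer.
\end{theorem}

We close in section \ref{counterexample} with a sequence of even algebraic integers for which density does hold.

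\begin{theorem}
\label{cubicthm}
For $n \geqslant 1$ let $\lambda_n$ be the positive root of:
\[
\lambda^n = 2(1 + \lambda + \dots + \lambda^{n-1}).
\]
Then $\log \lambda_n \in H_3^+$ for every $n$, and $\log \lambda_n \in H_3^-$ for every even $n$.
\end{theorem}

Since $\lambda_1 = 2$, the bound in theorem \ref{mainthm} is sharp: the smallest positive element of $H_3^+$ is exactly $\log 2$. At $\lambda_2 = 1 + \sqrt{3}$ density holds for both signs at once. We do not determine the sets $H_d^\epsilon$ completely.

\medskip
\noindent\textbf{AI Disclosure.}
This paper, including its proofs, was produced by Claude (Anthropic).

\section{Background}
\label{background}

\subsection{Uniform Expanders}

All our interval maps are continuous and piecewise strictly monotone. A lap is a maximal closed interval of monotonicity, and a turning point is a common endpoint of two laps. The shape of a map is $+$ if it increases on its first lap and $-$ otherwise. The itinerary of a point records, for each iterate, the turning point it equals or else the lap it lies in.

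A uniform expander of slope $\lambda > 1$ is a self-map of a compact interval which is affine with slope $\pm \lambda$ on each lap. Entropy is the exponential growth rate of the number of laps of the iterates, and for a uniform expander it equals $\log \lambda$ \cite{MSz}. It depends only on the shape and on the itineraries of the turning points \cite{MT}.

The polynomials form a full family \cite[section II.4]{MS}. We use this in the following form.

\begin{lemma}
\label{realization}
Let $T$ be a uniform expander with $d$ laps and shape $\epsilon$ which sends endpoints to endpoints. Then there is an $f \in P_d^\epsilon$ whose critical points have the same itineraries as the turning points of $T$.
\end{lemma}

(To apply the statement in \cite{MS}, first blow up the iterated preimages of the periodic turning points to intervals, so that these turning points become attracting. The itineraries do not change.)

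We say that $f$ realizes $T$. Then $h(f) = \log \lambda$. Distinct points have distinct itineraries under $T$, and distinct itineraries determine the order of the points. So any strict inequality between points on the turning orbits of $T$ holds for the corresponding points of $f$. An equality also carries over provided the common orbit goes on to hit a turning point, because $f$ is injective on each lap.

\subsection{Real Polynomials}

We collect the results on polynomials which we need.

\begin{theorem}
\label{facts}
Let $f \in P_d^\epsilon$.
\begin{enumerate}
\item For each non-repelling cycle of $f$ in $I$ there is an interval, attracted to the cycle, which contains a critical point and has a point of the cycle in its closure.
\item If the iterates of a nondegenerate interval in $I$ are pairwise disjoint, then the interval is attracted to a cycle.
\item Entropy is continuous on the compact space of polynomial self-maps of $I$ of degree at most $d$.
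\item If $g \in P_d^\epsilon$ is conjugate to $f$ by an increasing homeomorphism of $I$, and all cycles of $f$ and $g$ in $I$ are repelling, then $f = g$.
\item Every real polynomial is a limit of real polynomials of the same degree whose critical points all converge to attracting cycles or to infinity.
\end{enumerate}
\end{theorem}

Part (1) is Singer's theorem \cite{Si} applied on the real line, where $f$ has negative Schwarzian derivative. Part (2) is the absence of wandering intervals \cite[chapter IV]{MS}, and part (3) is \cite[corollary 4.2]{MTr}. Part (4) is the rigidity theorem of \cite{KSS1} together with the absence of invariant line fields \cite{Sh}. Part (5) is proved in \cite{KSS2}. Only part (1) is needed for theorems \ref{mainthm} and \ref{eventhm}.

\subsection{Eigenmetrics}

Let $g \in P_d^\epsilon$ have entropy $\log \lambda > 0$. By \cite{MT} there is a continuous, nondecreasing and nonconstant function $\pi : I \to \mathbb{R}$ such that $b(x, y) = |\pi(x) - \pi(y)|$ satisfies:
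\begin{equation}
\label{eigen}
b(g(x), g(y)) = \lambda\, b(x, y) \quad \text{whenever $x$ and $y$ lie in a common lap.}
\end{equation}
If the critical points cut $[x, y]$ at $x = x_0 < x_1 < \dots < x_r = y$, it follows that:
\[
\lambda\, b(x, y) = \sum_{i=1}^r b(g(x_{i-1}), g(x_i)).
\]
This is the sum rule of \cite[section 4]{Ke}. We call $b$ an eigenmetric and $\pi$ a coordinate for $g$. We may rescale and translate $\pi$ freely, and we do not assume that it is otherwise unique.

By \eqref{eigen} there is a uniform expander $G$ of slope $\lambda$ on $\pi(I)$ with $G \circ \pi = \pi \circ g$. We call it a model of $g$. On the image of each lap of $g$, which may be a single point, $G$ is affine and has the same orientation as $g$.

\section{Zeros of the Eigenmetric}
\label{zeros}

Throughout this section $g \in P_d^\epsilon$ has entropy $\log \lambda > 0$, with coordinate $\pi$ and model $G$. We relate the intervals on which $\pi$ is constant to the cycles of $G$.

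Near a point $z$ of period $p$ we have $|G^p(x) - z| = \lambda^p |x - z|$. So an orbit of $G$ which converges to a cycle must land on it.

\begin{lemma}
\label{zerolemma}
Let $J \subseteq I$ be an interval.
\begin{enumerate}
\item $\pi$ is constant on $J$ if and only if it is constant on $g(J)$.
\item If $J$ is attracted to a cycle of $g$, then $\pi$ is constant on $J$.
\item The image under $\pi$ of a non-repelling cycle of $g$ contains $\pi(\gamma)$ for some critical point $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eigen}. In part (2) every point of $\pi(J)$ lands on one cycle of $G$. Thus the interval $\pi(J)$ is countable, and so it is a point. Part (3) follows from part (2), theorem \ref{facts}(1), and the continuity of $\pi$.
\end{proof}

\begin{corollary}
\label{hypcor}
Suppose $g$ is hyperbolic. Then for each critical point $\gamma$, the orbit of $\pi(\gamma)$ lands on a cycle of $G$ which contains $\pi(\gamma')$ for some critical point $\gamma'$. Moreover $\lambda$ is an algebraic integer.
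\end{corollary}

\begin{proof}
The orbit of $\pi(\gamma)$ lands on the image of an attracting cycle, so lemma \ref{zerolemma}(3) gives the first claim. These finite orbits and the endpoints of $\pi(I)$ define a Markov partition for $G$. The lengths of its intervals form an eigenvector of the transition matrix with eigenvalue $\lambda$.
\end{proof}

\begin{lemma}
\label{injlemma}
Suppose there is no critical point $\gamma$ for which $\pi(\gamma)$ is periodic under $G$. Then all cycles of $g$ in $I$ are repelling and $\pi$ is injective.
\end{lemma}

\begin{proof}
The first claim follows from lemma \ref{zerolemma}(3). Suppose a fiber $J = \pi^{-1}(x)$ is nondegenerate. If the orbit of $x$ were infinite, the iterates of $J$ would be pairwise disjoint and not attracted to a cycle, contradicting theorem \ref{facts}(2). So some $g^p$ maps a nondegenerate fiber into itself. By hypothesis the cycle of this fiber contains no critical point. Thus $g^{2p}$ is an increasing self-map of a nondegenerate compact interval. Such a map has a non-repelling fixed point, which contradicts the first claim.
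\end{proof}

\section{Folded Zigzags}
\label{folds}

In this section we construct uniform expanders of a prescribed slope in which exactly one turning point never returns to the set of turning points. No polynomials are involved yet.

Fix $\lambda > 1$ and let $k = \lceil \lambda \rceil - 1$. The zigzag of slope $\lambda$ is:
\[
S = S_\lambda : [0, 1] \to [0, 1], \quad S(x) = \operatorname{dist}(\lambda x, 2\mathbb{Z} + 1).
\]
Its turning points are $t_j = j/\lambda$ for $1 \leqslant j \leqslant k$. We have $S(0) = 1$, while $S(t_j)$ is $0$ for odd $j$ and $1$ for even $j$. Each branch has the form $x \mapsto \pm \lambda x + m$ with $m$ an odd integer. When $\lambda \leqslant 2$ we have $S(x) = |1 - \lambda x|$, which is the tent map restricted to its core.

For $\lambda > \sqrt{2}$ the map $S$ is exact, meaning that every nondegenerate interval is eventually mapped onto $[0, 1]$. This is standard for tent maps. For $\lambda > 2$ an interval grows by a factor of at least $\lambda/2$ until it contains two turning points, and then its image is $[0, 1]$.

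Choose an endpoint $e \in \{0, 1\}$ and a point $y$ in the interior of the lap containing $e$. Let $c = (e + y)/2$ and let $F$ be the closed interval between $c$ and $e$. The corresponding \emph{fold} of $S$ at $e$ is:
\[
T(x) = \begin{cases}
S(2c - x) & x \in F, \\
S(x) & x \notin F.
\end{cases}
\]
It is a uniform expander of slope $\lambda$ with turning points $t_1, \dots, t_k$ and $c$. Note that $T(e) = S(y)$.

\begin{definition}
\label{freedef}
The fold is free if:
\begin{enumerate}
\item the $S$ orbit of $y$ reaches one of the points $t_j$ without entering $F$,
\item $T^n(c)$ is not a turning point of $T$ for any $n \geqslant 1$.
\end{enumerate}
\end{definition}

For example, let $\lambda$ be the golden mean and $e = 0$. Then $S^3(x) = \lambda^3 x$ for $x \leqslant \lambda^{-3}$, we have $S(\lambda^{-3}) = t_1$, and $\lambda^{-3}/2$ is the smallest point of a cycle of period $6$ which avoids $t_1$. The fold with $y = \lambda^{-3}$ is therefore not free, as $c$ is periodic. The fold with $y = \lambda^{-6}$ is free.

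We begin with two lemmas which supply candidates for $y$.

\begin{lemma}
\label{endlemma}
For every $M \geqslant 1$ there is a neighborhood of $e$ in $[0, 1]$ on which $S^M$ is affine and:
\[
|S^i(x) - e| \geqslant \lambda |x - e|, \quad 1 \leqslant i \leqslant M.
\]
Consequently, if $y$ is close enough to $e$ then $T^i(F) \cap F = \emptyset$ for $1 \leqslant i \leqslant M$.
\end{lemma}

\begin{proof}
Since $e$ is an endpoint, each $S^i$ is affine near $e$. If $S^i(e) = e$ then $|S^i(x) - e| = \lambda^i |x - e|$ near $e$. If $S^i(e) \neq e$ the inequality holds near $e$ by continuity.

For $x \in F$ the point $2c - x$ has distance between $|F|$ and $2|F|$ from $e$. So its first $M$ images under $S$ lie outside $F$, and they are the first $M$ images of $x$ under $T$.
\end{proof}

\begin{lemma}
\label{preimagelemma}
Let $\lambda > \sqrt{2}$, and let $z \in (0, 1)$ be a point which is not on the $S$ orbit of $e$. For every small enough $\delta > 0$ there are points $y, y'$ within $2\delta$ of $e$ and an integer $n \geqslant 1$ such that:
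\[
S^n(y) = S^{n+1}(y') = z,
\]
and such that up to these times both orbits stay at distance greater than $\delta$ from $e$.
\end{lemma}

\begin{proof}
The turning points map to $0$ and $1$, which are not turning points. So there is an $\eta > 0$ such that if $J$ is an interval with $|J| < \eta$, then the number of turning points in $J$ plus the number in $S(J)$ is at most one. By exactness there is an $l$ such that $S^l$ and $S^{l+1}$ map every interval of length at least $\eta$ onto $[0, 1]$. Choose $M$ with $(\lambda^2/2 - 1)\lambda^M > \lambda + 1$.

Let $W = \{ x \in [0, 1] \mid |x - e| > \delta \}$ and define intervals:
\[
J_0 = \{ x \in W \mid |x - e| < 2\delta \}, \quad J_{i+1} = S(J_i) \cap W.
\]
Each point of $J_i$ is the image under $S^i$ of a point of $J_0$ whose orbit stays in $W$ up to time $i$. For small $\delta$, lemma \ref{endlemma} gives $|J_M| = \lambda^M \delta$. Whenever $|J_i| < \eta$ we have:
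\[
|J_{i+2}| \geqslant \frac{\lambda^2}{2} |J_i| - (\lambda + 1)\delta.
\]
By the choice of $M$, the lengths $|J_M|, |J_{M+2}|, \dots$ increase by at least a fixed positive amount until some $|J_i| \geqslant \eta$.

This $J_i$ meets both $S^{-l}(z)$ and $S^{-l-1}(z)$. The preimages of $z$ of order at most $l+1$ form a finite set, which is independent of $\delta$ and does not contain $e$. It lies in $W$ for small $\delta$, so we may take $n = i + l$.
\end{proof}

\begin{proposition}
\label{freeprop}
Let $\lambda > \sqrt{2}$ be an algebraic integer which is not even, and let $e \in \{0, 1\}$. Then $S$ has free folds at $e$ with $c$ arbitrarily close to $e$.
\end{proposition}

\begin{proof}
Let $R = \mathbb{Z}[\lambda, \lambda^{-1}]$. The ring $R/2R$ is the quotient of $\mathbb{F}_2[x, x^{-1}]$ by the minimal polynomial of $\lambda$. This polynomial is not a monomial modulo $2$, so $1 \notin 2R$.

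Since $\lambda > 1$, the product formula gives an absolute value $\| \cdot \|$ on $\mathbb{Q}(\lambda)$, archimedean or not, with $\theta = \|\lambda\| < 1$. We normalize it to satisfy the triangle inequality. Let $A$ be the largest value of $\|m\|$ over the branches $\pm \lambda x + m$ of $S$. Choose $M$ and $B$ with:
\[
\frac{2\theta^M}{1 - \theta} \leqslant \frac{1}{2}, \quad B = \frac{8A}{1 - \theta} + 1.
\]
As $\theta B + A \leqslant B$, the condition $\|x\| \leqslant B$ is preserved by $S$. In particular it holds along the orbit of $e$.

The inverse of the first branch of $S$ is $x \mapsto (1 - x)/\lambda$. It maps $(0, 1)$ into itself and fixes $x_0 = 1/(1 + \lambda)$. Applying it $r$ times to $t_1$ gives the point:
\[
z = x_0 + (-\lambda)^{-r}(t_1 - x_0).
\]
Fix $r$ so large that $\|z\| > B$. Then $z$ is not on the orbit of $e$, and we take $y, y'$ and $n$ from lemma \ref{preimagelemma}. Both points lie in $R$, since $t_1 \in R$ and the inverse branches of $S$ preserve $R$. Both have absolute value greater than $B$, since they are iterated preimages of $z$.

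We claim that $y$ and $y'$ are not both congruent to $e$ modulo $2R$. For $x \in R \cap [0, 1]$ we have:
\[
S(x) \equiv \lambda x + 1 \pmod{2R}.
\]
So if the claim failed we would have $S^n(e) \equiv z \equiv S^{n+1}(e)$, and hence $\lambda^n(S(e) - e) \in 2R$. But $S(e) - e$ is congruent to $1$ if $e = 0$ and to $\lambda$ if $e = 1$. This contradicts $1 \notin 2R$. After renaming we may assume $y - e \notin 2R$.

Let $T$ be the fold defined by $y$. We have $|F| < \delta$, and the orbit from $z$ to $t_1$ lies in $(0, 1)$. So condition (1) of definition \ref{freedef} holds for small $\delta$. We also take $\delta$ small enough that $T^i(F) \cap F = \emptyset$ for $1 \leqslant i \leqslant M$.

By our choice of $y$ we have $2c \in R$ and $c \notin R$. Thus every branch of $T$ has the form $x \mapsto \pm \lambda x + \rho$ with $\rho \in R$. Since $\lambda$ is a unit of $R$, no point on the orbit of $c$ lies in $R$. In particular this orbit avoids all the points $t_j$.

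It remains to show that $c$ is not periodic. Suppose it is, and let $X$ be the maximum of $\|x\|$ over its cycle. The formulas for the branches of $T$ give $X \leqslant \theta X + A + 2\|c\|$, so:
\[
X \leqslant \frac{A + 2\|c\|}{1 - \theta}.
\]
Since $c \in F$, the $M$ points which precede $c$ in the cycle lie outside $F$. At these points $T$ agrees with $S$. Therefore:
\[
\|c\| \leqslant \theta^M X + \frac{A}{1 - \theta} \leqslant \frac{\|c\|}{2} + \frac{2A}{1 - \theta}.
\]
This gives $\|c\| \leqslant 4A/(1 - \theta)$, and then $\|y\| = \|2c - e\| \leqslant B$. This is a contradiction, so the fold is free.
\end{proof}

Smaller slopes are reached by renormalization.

\begin{corollary}
\label{tentcor}
Let $1 < \lambda < 2$ and suppose $t_1$ is periodic under $S$. Then for each $e \in \{0, 1\}$, the map $S$ has free folds at $e$ with $c$ arbitrarily close to $e$.
\end{corollary}

\begin{proof}
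We have $S^p(0) = 0$ for some $p$, so $\lambda$ is a root of a polynomial whose coefficients are all $\pm 1$. Thus $\lambda$ is an algebraic unit. In particular it is not even and $\lambda \neq \sqrt{2}$. If $\lambda > \sqrt{2}$ we apply proposition \ref{freeprop}.

Suppose $\lambda < \sqrt{2}$, and use induction on the number of times $\lambda$ must be squared to exceed $\sqrt{2}$. The intervals:
\[
K_0 = [0, \lambda - 1], \quad K_1 = [1 + \lambda - \lambda^2, 1]
\]
are disjoint. The map $S$ exchanges them and is affine on $K_0$. Moreover:
\[
S^2((\lambda - 1)x) = (\lambda - 1) S_{\lambda^2}(x), \quad 0 \leqslant x \leqslant 1.
\]
So $S^2$ on $K_e$ is affinely conjugate to $S_{\lambda^2}$, with $e$ corresponding to $0$. In particular the turning point of $S_{\lambda^2}$ is periodic.

Take a free fold of $S_{\lambda^2}$ at $0$, and carry its point $y$ to $K_e$ by this conjugacy. We get a fold $T$ of $S$ at $e$ which exchanges $K_0$ and $K_1$, and whose second iterate on $K_e$ is conjugate to the given free fold. The turning point of $S_{\lambda^2}$ corresponds to $t_1$ if $e = 1$, and to the preimage of $t_1$ in $K_0$ if $e = 0$. Thus both conditions of definition \ref{freedef} pass to $T$.
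\end{proof}

\section{A First Return Determines the Model}
\label{firstreturns}

We now pass to polynomials. In this section $T$ is one of the following maps:
\begin{itemize}
\item[(i)] the zigzag $S$ itself, where $\lambda < 2$ and $t_1$ is not periodic,
\item[(ii)] a free fold at $e = 1$,
\item[(iii)] a free fold at $e = 0$, where $\lambda < 2$ and $1 - \lambda c > \max(1/\lambda, \lambda - 1)$.
\end{itemize}
In case (i) we put $c = t_1$. Then in every case $T^n(c)$ is not a turning point for any $n \geqslant 1$.

Let $w$ be the maximum of $T$. Thus $w = 1$ in cases (i) and (ii), while $w = T(c) = 1 - \lambda c$ in case (iii). From now on we restrict $T$ to $[0, w]$. All of its turning points lie in $(0, w)$, and:
\begin{equation}
\label{coreineq}
0 < T(0) \leqslant w, \quad 0 < T(w) < w.
\end{equation}

Let $l$ be the number of laps of $T$. We say that $T$ \emph{fits} $(d, \epsilon)$ if either $T$ has shape $\epsilon$ and $d \geqslant l$, or else $T$ has shape $-$, $\epsilon = +$ and $d \geqslant l + 1$.

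Suppose $T$ fits $(d, \epsilon)$. We extend it to a map $\widehat{T}$ of the real line with slope $\pm \lambda$, shape $\epsilon$, and $d$ laps. Fix a small $\sigma > 0$. If the shape has to be changed, add a turning point at $-\sigma$ and let $w' = \widehat{T}(-\sigma) = w + \lambda \sigma$. Otherwise let $w' = w$. Place any further turning points in $(w', w' + \sigma)$. By \eqref{coreineq} we may assume that $\widehat{T}$ maps $[w, w' + \sigma]$ into $(0, w)$.

The interval $[0, w']$ is invariant and contains the image of a neighborhood of each turning point. So its iterated preimages form an increasing sequence of intervals, which is bounded because $\lambda > 1$. On the closure of their union $\widehat{T}$ is a uniform expander with $d$ laps which sends endpoints to endpoints. By lemma \ref{realization} it is realized by some $f \in L_d^\epsilon(\log \lambda)$.

For $g \in P_d^\epsilon$ near $f$, call a critical point \emph{inner} if it corresponds to a turning point of $T$. Write $\gamma_j$ and $\gamma$ for the critical points of $g$ corresponding to $t_j$ and $c$. Let $u$ be the smallest inner critical value, let $v$ be the largest among $g(u)$ and the inner critical values, and let $K = [u, v]$. The points $u$ and $v$ depend continuously on $g$. For $g = f$ they correspond to $0$ and $w$.

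\begin{lemma}
\label{corelemma}
Let $g \in L_d^\epsilon(\log \lambda)$ be close enough to $f$. Then $g(K) \subseteq K$, the critical points in $K$ are exactly the inner ones, and no coordinate $\pi$ for $g$ is constant on $K$.
\end{lemma}

\begin{proof}
Let $v'$ be the largest among $v$ and all the critical values of $g$, and let $K' = [u, v']$. Any finite set of strict inequalities between points on the turning orbits of $\widehat{T}$ holds for $f$, and hence for $g$. So the inner critical points lie in $(u, v)$, the others lie outside $K'$, and all critical values lie in $K'$. In the same way $u < g(u)$, and both $g(v)$ and $g(v')$ lie in $(u, v)$. It follows that $g(K') \subseteq K \subseteq K'$.

Suppose $\pi$ is constant on $K$. By lemma \ref{zerolemma}(1) it is constant on $K'$, which contains every critical value of $g^n$. So $\pi \circ g^n$ is constant outside the first and last laps of $g^n$, and its total variation is at most $2|\pi(I)|$. By \eqref{eigen} this variation equals $\lambda^n |\pi(I)|$, which is impossible for large $n$.
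\end{proof}

\begin{lemma}
\label{locklemma}
Let $g \in L_d^\epsilon(\log \lambda)$ be close enough to $f$. Then any coordinate $\pi$ for $g$ can be normalized so that $\pi(K) = [0, w]$ and the model $G$ equals $T$ on $[0, w]$.
\end{lemma}

\begin{proof}
Translate $\pi$ so that $\pi(u) = 0$. We first locate the points $\pi(\gamma_j)$.

In cases (i) and (iii) we have $k = 1$, $u = g(\gamma_1)$ and $g([u, \gamma_1]) = K$. So $\pi(\gamma_1) > 0$ by lemmas \ref{zerolemma}(1) and \ref{corelemma}. We rescale to get $\pi(\gamma_1) = t_1$, and then $G(t_1) = 0$. In case (i) this gives $G(x) = |1 - \lambda x|$ on $\pi(K)$ and $\pi(v) = G(0) = 1$, which completes the proof in that case.

In cases (ii) and (iii) every $t_j$ is mapped to $e$ by an iterate of $T$, and $e$ is mapped to some $t_i$ by condition (1) of definition \ref{freedef}. So under $f$ the critical points corresponding to the $t_j$ land on a superattracting cycle. Each of the finitely many points on their orbits has a neighborhood which lies in an attracting basin for all $g$ near $f$. By lemma \ref{zerolemma}(2), $\pi$ is constant on these neighborhoods. Therefore, for $m$ and $m'$ in any fixed finite range:
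\begin{equation}
\label{relations}
T^m(t_j) = T^{m'}(t_{j'}) \quad \Longrightarrow \quad \pi(g^m(\gamma_j)) = \pi(g^{m'}(\gamma_{j'})).
\end{equation}

In case (ii) we have $0 < T(c) < 1$, so neither $u$ nor $v$ is $g(\gamma)$. Then \eqref{relations} shows that $G(0) = \pi(v)$, and that $G(\pi(\gamma_j))$ is $0$ for odd $j$ and $\pi(v)$ for even $j$. By lemma \ref{corelemma} we can rescale to get $\pi(v) = 1$. The first $k$ laps of $G$ in $\pi(K)$ then map onto $[0, 1]$, so each has length $1/\lambda$.

In both remaining cases we now know that $\pi(\gamma_j) = t_j$ and $G(t_j) = S(t_j)$ for all $j$. So on each lap other than the one corresponding to $F$, the map $G$ is given by the same affine formula as $T$. The only unknown is $\tau = \pi(\gamma)$. If $S_e$ is the affine map which agrees with $S$ near $e$, then on the remaining lap:
\[
G(x) = S_e(2\tau - x).
\]

Let $N \geqslant 1$ be the time of the first return of $e$ to the set of turning points of $T$, say $T^N(e) = t_i$. Let $x$ be the endpoint of $K$ with $\pi(x) = e$. For $g$ near $f$, the points $g(x), \dots, g^{N-1}(x)$ visit the same laps as $T(e), \dots, T^{N-1}(e)$, and none of these laps is $F$. Let $\Psi$ be the composition of $S_e$ with the corresponding affine branches. Using \eqref{relations} we obtain:
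\[
\Psi(2\tau - e) = G^N(e) = t_i = T^N(e) = \Psi(2c - e).
\]
Since $\Psi$ has slope $\pm \lambda^N$, we conclude that $\tau = c$. In case (iii) this also gives $\pi(v) = G(c) = w$. Thus $G = T$ on $\pi(K) = [0, w]$.
\end{proof}

\begin{proposition}
\label{obstruction}
If $T$ fits $(d, \epsilon)$, then some neighborhood of $f$ in $L_d^\epsilon(\log \lambda)$ contains no hyperbolic map.
\end{proposition}

\begin{proof}
Suppose a map $g$ as in lemma \ref{locklemma} is hyperbolic. By corollary \ref{hypcor} there is a critical point $\gamma'$ with $T^n(c) = \pi(\gamma')$ for arbitrarily large $n$. The orbit of $c$ does not return to a turning point, so $\gamma'$ is not inner. Thus $\gamma' \notin K$, and since $\pi$ is monotone we get $T^n(c) \in \{0, w\}$.

By \eqref{coreineq}, every preimage of $0$ under $T$ is a turning point, and every preimage of $w$ is a turning point or $0$. So $T^{n-1}(c)$ or $T^{n-2}(c)$ is a turning point. For $n \geqslant 3$ this is a contradiction.
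\end{proof}

\section{Thurston's Question}
\label{mainproof}

To prove the first two theorems it now suffices to choose a map $T$ for each slope.

\begin{proof}[Proof of theorem \ref{mainthm}]
Let $\lambda = e^h \in (1, 2)$. If $t_1$ is not periodic under $S_\lambda$, take $T = S_\lambda$. It has two laps and shape $-$, so it fits $(d, \epsilon)$ for every $d \geqslant 3$ and both signs.

If $t_1$ is periodic we use corollary \ref{tentcor}. For $\epsilon = -$ take a free fold at $1$. For $\epsilon = +$ take a free fold at $0$ with $c$ small enough for case (iii). Either way $T$ has three laps and shape $\epsilon$, so it fits $(d, \epsilon)$. In all cases proposition \ref{obstruction} gives the required open set.
\end{proof}

\begin{proof}[Proof of theorem \ref{eventhm}]
If $\log \lambda \in H_d^\epsilon$ then the isentrope contains a hyperbolic map, so $\lambda$ is an algebraic integer by corollary \ref{hypcor}. Suppose it is not even. Proposition \ref{freeprop} gives a free fold $T$ at $1$. It has shape $-$ and $\lceil \lambda \rceil + 1$ laps, so it fits $(d, \epsilon)$ under either hypothesis. Then proposition \ref{obstruction} contradicts $\log \lambda \in H_d^\epsilon$.
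\end{proof}

\section{Cubic Isentropes with Dense Hyperbolicity}
\label{counterexample}

In section \ref{folds} a congruence modulo $2$ kept two turning orbits apart. For even slopes this congruence is vacuous, and we now give slopes for which the two turning orbits of a cubic model always merge. This will prove theorem \ref{cubicthm}. Persistent merging of orbits is known to produce intervals of constant entropy in other families, see \cite{CM}.

Fix $n \geqslant 1$ and a sign $\epsilon = \pm 1$ with $\epsilon^n = 1$. Let $\lambda = \lambda_n$ and $L = L_3^\epsilon(\log \lambda)$. Summing the geometric series gives:
\[
\lambda^n(3 - \lambda) = 2, \quad 2 \leqslant \lambda < 3.
\]
For a map in $L$ we normalize its coordinate by $\pi(\pm 1) = \pm 1$. The model sends $\pm 1$ to $\pm \epsilon$, so for some $a$ it has the form:
\[
G_a(x) = \begin{cases}
\epsilon(\lambda x + \lambda - 1) & -1 \leqslant x \leqslant c_1, \\
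\epsilon(a - \lambda x) & c_1 \leqslant x \leqslant c_2, \\
\epsilon(\lambda x - \lambda + 1) & c_2 \leqslant x \leqslant 1.
\end{cases}
\]
Here $c_1 = (a - \lambda + 1)/(2\lambda)$ and $c_2 = (a + \lambda - 1)/(2\lambda)$ are the images of the critical points. The map $G_a$ preserves $I$ exactly when $|a| \leqslant 3 - \lambda$. We consider only these parameters, and for them $-1 < c_1 < c_2 < 1$.

\begin{lemma}
\label{mergelemma}
For every $a$ we have $G_a^{n+1}(c_1) = G_a^{n+1}(c_2) = \epsilon \lambda^n a/2$.
\end{lemma}

\begin{proof}
Let $\alpha = (3 - \lambda - a)/2$ and $\beta = (3 - \lambda + a)/2$. These numbers lie in $[0, 1]$ and satisfy $\lambda^n(\alpha + \beta) = 2$. The first lap has length $(2 - \alpha)/\lambda$ and the last has length $(2 - \beta)/\lambda$. We claim that for $0 \leqslant i \leqslant n$:
\[
G_a^{i+1}(c_1) = \epsilon^{i+1}(1 - \lambda^i \alpha), \quad G_a^{i+1}(c_2) = -\epsilon^{i+1}(1 - \lambda^i \beta).
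\]
This holds for $i = 0$. It passes from $i$ to $i+1$ as long as the two points lie in the laps containing $\epsilon^{i+1}$ and $-\epsilon^{i+1}$ respectively. For $i \leqslant n-2$ they do, since $\lambda^{i+1}\alpha$ and $\lambda^{i+1}\beta$ are at most $2/\lambda \leqslant 1$. For $i = n-1$ we have $\epsilon^{i+1} = 1$, and the required inequalities are:
\[
\lambda^n \alpha \leqslant 2 - \beta, \quad \lambda^n \beta \leqslant 2 - \alpha.
\]
Both follow from $\lambda^n(\alpha + \beta) = 2$. Finally $1 - \lambda^n \alpha = -(1 - \lambda^n \beta) = \lambda^n a/2$.
\end{proof}

By an \emph{address} of a point we mean any sequence of closed laps containing its successive iterates. Let $\mathcal{A}$ be the set of $a$ for which $G_a$ has a periodic turning point.

\begin{lemma}
\label{addresslemma}
If the first turning points of $G_a$ and $G_{a'}$ have an address in common then $a = a'$. Moreover $\mathcal{A}$ is dense in the parameter interval.
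\end{lemma}

\begin{proof}
Suppose $a \neq a'$. Let $\Delta_i$ be the difference between the two orbits at time $n + 1 + i$, divided by $a - a'$. This sequence is bounded. By lemma \ref{mergelemma} and the formula for $G_a$:
\[
\Delta_0 = \epsilon \lambda^n/2, \quad \Delta_{i+1} \in \{ \epsilon \lambda \Delta_i, \ \epsilon(1 - \lambda \Delta_i) \}.
\]
Thus $|\Delta_{i+1}| - 1 \geqslant 2(|\Delta_i| - 1)$, and so $|\Delta_i| \leqslant 1$ for all $i$. For $n \geqslant 2$ this already fails at $i = 0$. For $n = 1$ we have $\epsilon = 1$, $\lambda = 2$ and $\Delta_0 = 1$.ted Then $\Delta_1 = -1$, and $\Delta_2$ is $-2$ or $3$. This is again a contradiction.

So the itinerary of $G_a^{n+1}(c_1)$ is not constant on any interval of parameters. Hence every such interval contains an $a$ for which the orbit of this point hits a turning point. By lemma \ref{mergelemma} that turning point is periodic.
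\end{proof}

\begin{proposition}
\label{nonperiodicprop}
Suppose $f \in L$ has a model $G_a$ with $a \notin \mathcal{A}$. Then $f$ is a limit of hyperbolic maps in $L$.
\end{proposition}

\begin{proof}
Choose $a_j \in \mathcal{A}$ converging to $a$, and let $f_j \in L$ realize $G_{a_j}$. By lemma \ref{mergelemma} both critical points of $f_j$ land on a superattracting cycle, so $f_j$ is hyperbolic.

After passing to a subsequence, $f_j$ converges to a polynomial $g$ of degree at most $3$. It has entropy $\log \lambda$ by theorem \ref{facts}(3), so it is not monotone on $I$. As $g(I) \subseteq I$ and $g(\pm 1) = \pm \epsilon$, it has two turning points in $(-1, 1)$. Thus $g \in L$. Let $G_{a'}$ be a model of $g$.

Choose an address $\omega_j$ of the first turning point of $G_{a_j}$, and assume $\omega_j \to \omega$. Since laps are closed, $\omega$ is an address of the first turning point for both $G_a$ and $g$. So it is one for $G_{a'}$ as well, and $a' = a$ by lemma \ref{addresslemma}. By lemma \ref{injlemma}, $f$ and $g$ are both conjugate to $G_a$ by increasing homeomorphisms and have only repelling cycles in $I$. Theorem \ref{facts}(4) gives $f = g$.
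\end{proof}

For $a \in \mathcal{A}$ we will show that $f$ is a limit of interior points of $L$. We need a transversality lemma. Its proof is the usual argument by Thurston's contraction principle, as in \cite{Ts} and \cite{LSS}.

\begin{lemma}
\label{translemma}
Let $f \in P_d^\epsilon$. Let $X \subset I$ be a finite set which contains no critical point and satisfies $f(X) \subseteq X$. Let $C$ be the set of critical points whose images lie in $X$. As $q$ ranges over real polynomials of degree at most $d-2$ and $\xi$ over $\mathbb{R}^X$, the numbers:
\[
q(x) + f'(x)\xi_x - \xi_{f(x)} \quad (x \in X), \qquad q(\gamma) - \xi_{f(\gamma)} \quad (\gamma \in C)
\]
can simultaneously take any prescribed real values.
\end{lemma}

\begin{proof}
Suppose a linear combination of these expressions, with coefficients $\alpha_x$ and $\beta_\gamma$, vanishes for all $q$ and $\xi$. Put $\beta_\gamma = 0$ for critical points outside $C$, and let:
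\[
\Phi(z) = \sum_{x \in X} \frac{\alpha_x f'(x)}{z - x}.
\]
Taking $q(z) = f'(z)/(z - \gamma)$ gives $\Phi(\gamma) = \beta_\gamma f''(\gamma)$ for each critical point $\gamma$. The coefficient of $\xi_y$ gives:
\[
\alpha_y f'(y) = \sum_{f(x) = y} \alpha_x + \sum_{f(\gamma) = y} \beta_\gamma, \quad y \in X.
\]
The residues of $\zeta \mapsto \Phi(\zeta) / \big( f'(\zeta)(f(\zeta) - z) \big)$ sum to zero. Therefore:
\[
\sum_{f(\zeta) = z} \frac{\Phi(\zeta)}{f'(\zeta)^2} = \sum_{x \in X} \frac{\alpha_x}{z - f(x)} + \sum_{\gamma \in C} \frac{\beta_\gamma}{z - f(\gamma)} = \Phi(z).
\]
Integrating with respect to area over a large disc $D$ gives $\int_D |\Phi| \leqslant \int_{f^{-1}(D)} |\Phi|$. These integrals are finite and $f^{-1}(D)$ is relatively compact in $D$, so $\Phi = 0$. Hence all the $\alpha_x$ and $\beta_\gamma$ vanish.
\end{proof}

\begin{proposition}
\label{periodicprop}
Suppose $f \in L$ has a model $G = G_a$ with $a \in \mathcal{A}$. Then $f$ is a limit of hyperbolic maps in $L$.
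\end{proposition}

\begin{proof}
Let $c$ be a periodic turning point of $G$, with period $p$, and let $c'$ be the other turning point. Let $\gamma$ and $\gamma'$ be the corresponding critical points. Since $G$ is injective on periodic points, lemma \ref{mergelemma} shows that $c'$ is strictly preperiodic and lands on the cycle of $c$. So the set:
\[
P = \{ G^i(c), G^i(c') \mid i \geqslant 1 \}
\]
is finite, lies in $(-1, 1)$, and does not contain $c'$.

For $z \in P$ let $J_z = \pi^{-1}(z)$. As $G$ is finite-to-one, $J_z$ is a connected component of $f^{-1}(J_{G(z)})$ in $I$. Thus $f$ sends endpoints of $J_z$ to endpoints of $J_{G(z)}$, and for $z \neq c$ it maps $J_z$ homeomorphically onto $J_{G(z)}$. If $J_c$ were the single point $\gamma$, then $\gamma$ would be superattracting, contradicting lemma \ref{zerolemma}(2). Hence all the $J_z$ are nondegenerate. Since $f$ folds at $\gamma$, it maps a full neighborhood of $\gamma$ into $f(J_c)$. So $\gamma$ lies in the interior of $J_c$.

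We may therefore apply lemma \ref{translemma} to the set $X$ of endpoints of the $J_z$. For $x \in X \cup C$ prescribe the value $1$ if $f(x)$ is a left endpoint and $-1$ if it is a right endpoint. Replace $f$ by $f + sq$ and move each endpoint $x$ to $x + s\xi_x$. For small $s > 0$ we obtain disjoint intervals $J'_z$ such that $g = f + sq$ satisfies:
\begin{equation}
\label{trap}
g(J'_z) \subset \operatorname{int} J'_{G(z)} \quad (z \in P), \qquad g(\gamma') \in \operatorname{int} J'_{G(c')}.
\end{equation}
Here $\gamma$ and $\gamma'$ now denote the critical points of $g$. The first lies in the interior of $J'_c$ and the second lies in no $J'_z$.

These conditions are open, so by theorem \ref{facts}(5) they hold for a hyperbolic real cubic $g$ arbitrarily close to $f$. The critical values of $f$ lie in $(-1, 1)$, and the periodic points $\pm 1$ are repelling by lemma \ref{zerolemma}(3). So after an affine conjugacy close to the identity we have $g \in P_3^\epsilon$. It remains to show that $h(g) = \log \lambda$.

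Number the components of $I \setminus P$ from left to right. Let $A_{ij}$ be the number of times that $G$ maps the $i$-th component over the $j$-th. Their lengths form a positive eigenvector of $A$ with eigenvalue $\lambda$, so $A$ has spectral radius $\lambda$. By \eqref{trap} the same matrix describes how $g$ maps the components of $I \setminus \bigcup_z J'_z$ over one another. So $g^m$ has at least $\max_{i, j} (A^m)_{ij}$ laps, and $h(g) \geqslant \log \lambda$.

Suppose $h(g) = \log \mu$ with $\mu > \lambda$, and let $\pi'$ be a coordinate for $g$. The self-map $g^p$ of $J'_c$ has two laps, so \eqref{eigen} gives:
\[
\mu^p |\pi'(J'_c)| \leqslant 2 |\pi'(J'_c)|.
\]
As $\mu > 2$, the function $\pi'$ is constant on $J'_c$, and hence on every $J'_z$ by lemma \ref{zerolemma}(1). The lengths of the images under $\pi'$ of the complementary components then form a nonzero eigenvector of $A$ with eigenvalue $\mu$. This is a contradiction, so $g \in L$.
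\end{proof}

Every map in $L$ has a model, so theorem \ref{cubicthm} follows from propositions \ref{nonperiodicprop} and \ref{periodicprop}.

\begin{thebibliography}{KSS2}

\bibitem[BS1]{BS1} H. Bruin and S. van Strien, \emph{Monotonicity of entropy for real multimodal maps}, J. Amer. Math. Soc. 28 (2015), 1--61.

\bibitem[BS2]{BS2} H. Bruin and S. van Strien, \emph{On the structure of isentropes of polynomial maps}, Dyn. Syst. 28 (2013), 381--392.

\bibitem[CM]{CM} D. Cosper and M. Misiurewicz, \emph{Entropy locking}, Fund. Math. 241 (2018), 83--96.

\bibitem[Ke]{Ke} J. Kewarth, \emph{The local H\"older exponent of core entropy}, arXiv:2611.36712.

\bibitem[Ko]{Ko} O. Kozlovski, \emph{On the structure of isentropes of real polynomials}, J. Lond. Math. Soc. 100 (2019), 159--182.

\bibitem[KSS1]{KSS1} O. Kozlovski, W. Shen and S. van Strien, \emph{Rigidity for real polynomials}, Ann. of Math. 165 (2007), 749--841.

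\bibitem[KSS2]{KSS2} O. Kozlovski, W. Shen and S. van Strien, \emph{Density of hyperbolicity in dimension one}, Ann. of Math. 166 (2007), 145--182.

\bibitem[LSS]{LSS} G. Levin, W. Shen and S. van Strien, \emph{Transversality for critical relations of families of rational maps: an elementary proof}, in New Trends in One-Dimensional Dynamics, Springer, 2019.

\bibitem[MS]{MS} W. de Melo and S. van Strien, \emph{One-Dimensional Dynamics}, Springer, 1993.

\bibitem[MSz]{MSz} M. Misiurewicz and W. Szlenk, \emph{Entropy of piecewise monotone mappings}, Studia Math. 67 (1980), 45--63.

\bibitem[MT]{MT} J. Milnor and W. Thurston, \emph{On iterated maps of the interval}, in Dynamical Systems, Lecture Notes in Math. 1342, Springer, 1988, 465--563.

\bibitem[MTr]{MTr} J. Milnor and C. Tresser, \emph{On entropy and monotonicity for real cubic maps}, Comm. Math. Phys. 209 (2000), 123--178.

\bibitem[Sc]{Sc} K. Schmidt, \emph{On periodic expansions of Pisot numbers and Salem numbers}, Bull. London Math. Soc. 12 (1980), 269--278.

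\bibitem[Sh]{Sh} W. Shen, \emph{On the measurable dynamics of real rational functions}, Ergodic Theory Dynam. Systems 23 (2003), 957--983.

\bibitem[Si]{Si} D. Singer, \emph{Stable orbits and bifurcation of maps of the interval}, SIAM J. Appl. Math. 35 (1978), 260--267.

\bibitem[Th]{Th} W. Thurston, \emph{Entropy in dimension one}, in Frontiers in Complex Dynamics, Princeton University Press, 2014, 339--384.

\bibitem[Ts]{Ts} M. Tsujii, \emph{A simple proof for monotonicity of entropy in the quadratic family}, Ergodic Theory Dynam. Systems 20 (2000), 925--933.

\bibitem[vS]{vS} S. van Strien, \emph{Milnor's conjecture on monotonicity of topological entropy: results and questions}, in Frontiers in Complex Dynamics, Princeton University Press, 2014.

\end{thebibliography}

\end{document}
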